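# The Nash embedding theorem fails for $C^2$ metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$, a generic $C^2$ Riemannian metric has no isometric immersion of class $C^2$, or even $C^{1,1}$, into any Euclidean or Hilbert space, even locally. This settles the borderline case of Nash's embedding theorem. Conversely, a metric on a closed manifold has a $C^2$ isometric embedding if its second derivatives satisfy a square-Dini condition. For $n\ge4$ the two results match on the logarithmic scale: the modulus of continuity $(\log\frac1r)^{-\alpha}$ guarantees a $C^2$ isometric embedding if and only if $\alpha>\frac12$.

## 1. Introduction

### Previous results

Let $M$ be a closed smooth manifold. Nash [N] proved that a $C^k$ metric on $M$, with $k\ge3$, is induced by a $C^k$ embedding into a Euclidean space. Jacobowitz [J] extended this to the classes $C^{2,\beta}$, $0<\beta<1$, and Günther [G] gave a short proof. From the other side, Källén's theorem [K] gives a $C^2$ metric an isometric embedding of class $C^{1,\beta}$ for every $\beta<1$. The case in between has remained open:

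> Does every $C^2$ metric admit a $C^2$ isometric embedding into some Euclidean space? Does every $C^{1,1}$ metric admit a $C^{1,1}$ one?

De Lellis records the first question as open in [DL, §3.1]. Petrunin records the second in [P, Final remarks], in connection with a problem of Kapovitch and Lytchak [KL, §1.3].

The closest negative result is due to Cheng [C]. He constructs complete smooth metrics on $\mathbb R^n$ with bounded curvature and positive injectivity radius that have no Euclidean isometric immersion with bounded mean curvature. His planar metrics are $e^{2U}|dx|^2$, with control of $U$, $\nabla U$ and $\Delta U$, but not of $\nabla^2U$. His obstruction builds on [BK, M, T]: the curvature density cannot be written as a sum of Jacobians with controlled Lipschitz constants. That obstruction is absent for $C^{1,1}$ metrics. Their curvature density is locally the divergence of a Lipschitz vector field, hence a sum of two such Jacobians.

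### New results

A map is $C^{1,1}$ if it is $C^1$ with locally Lipschitz differential. A map $u$ *induces* $g$ if $g=du\cdot du$, that is, $g_{ij}=\partial_iu\cdot\partial_ju$. Both questions above have a negative answer.

**Theorem A.** *Let $M$ be a closed smooth manifold of dimension $n\ge2$. The space of $C^2$ Riemannian metrics on $M$ contains a dense $G_\delta$ set of metrics $g$ with the following property: no nonempty open subset of $(M,g)$ admits a $C^{1,1}$ isometric immersion into a Hilbert space.*

Theorem A follows from an explicit construction.

**Theorem B.** *Let $n\ge2$ and $0<\alpha<\frac16$, or let $n\ge4$ and $\alpha=\frac12$. There is a function $v\in C^2(\mathbb R^n)$ with*
$$|\nabla^2v(x)-\nabla^2v(y)|\le C\Big(\log\frac1{|x-y|}\Big)^{-\alpha}\qquad\big(0<|x-y|\le\tfrac12\big)$$
*such that the following holds. For every smooth symmetric 2-tensor $g_0$ and every $s\ne0$, the tensor $g_0+s\,v\,dx_2^2$ is not induced on any neighbourhood of $0$ by a $C^{1,1}$ map into a Hilbert space.*

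We also weaken the hypothesis under which $C^2$ embeddings are known to exist.

**Theorem C.** *Let $g$ be a $C^2$ metric on a closed smooth $n$-manifold. Suppose that, locally in coordinates, the second derivatives of $g$ have a modulus of continuity $\omega$ with*
$$\int_0^1\omega(r)^2\,\frac{dr}r<\infty .$$
*Then $g$ is induced by a $C^2$ embedding into $\mathbb R^q$, where $q$ depends only on $n$.*

Thus for $n\ge4$ the modulus $(\log\frac1r)^{-\alpha}$ is sufficient exactly when $\alpha>\frac12$. For $n=2,3$ we do not decide the range $\frac16\le\alpha\le\frac12$.

### Method

A Gram tensor similar to ours appears in the work of Wang and Zhu [WZ] on the heat kernel embedding $\Psi_t$ of [BBG]. They control the isometric embedding problem through the Gram matrix of the first and second derivatives of an $\ell^2$-valued map, with estimates independent of the target dimension. In their case the second-order block is totally symmetric to leading order:
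$$\partial_{ij}\Psi_t\cdot\partial_{kl}\Psi_t=\tfrac1{2t}\big(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}+O(t)\big).$$

We use the Gram tensor of second derivatives as an obstruction. For any isometric map it becomes totally symmetric after adding a term linear in $\nabla^2g$. We pair the corrected tensor with a nonnegative quartic form $L$ and follow the resulting number down the scales.

- The number essentially does not decrease on passing to thin slabs whose normal is a zero of $L$ (Lemma 3).
- It increases by about $\varepsilon^2$ when the curvature oscillates with amplitude $\varepsilon$ in the direction $e_1$ (Lemma 4).

We then write $e_1\otimes e_1$ as a combination of matrices $\xi\otimes\xi$, where the $\xi$ are zeros of $L$ or of nearby nonnegative quartics. This lets us cancel each oscillation of $\nabla^2g$ on nested slabs while keeping the gain. Repeating the process forces $\nabla^2u$ to be unbounded.

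Descending through thin regions to increase a bounded quantity is an idea from [BK, M]. Building a Hessian from nested rank-one pieces is the laminate technique; see for example [CFM]. For Theorem C we perturb a truncated heat kernel map using the right inverse given by its Gram matrix, as in [WZ]. We replace Günther's contraction by an iteration of Nash–Hörmander type [N, H].

## 2. The corrected Gram tensor

Our maps have separable image, so we take the target to be $\ell^2$. All norms of tensors are Hilbert–Schmidt norms. For maps into $\ell^2$ we write $w_i=\partial_iw$ and $w_{ij}=\partial_i\partial_jw$. If $\nabla w$ is Lipschitz, then $\nabla^2w\in L^\infty$, by Rademacher's theorem applied to the finite-dimensional projections of $w$. The bilinear identities below are checked on each component and then summed.

For $w$ as above and a symmetric 2-tensor $g\in W^{2,\infty}$ on a ball in $\mathbb R^n$, put
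$$T[w,g]_{ijkl}=w_{ij}\cdot w_{kl}+\tfrac12(\partial_{ij}g_{kl}+\partial_{kl}g_{ij}).$$
For maps $y,z\in W^{2,\infty}$, mollification gives the distributional identity
$$y_{ij}\cdot z_{kl}-y_{il}\cdot z_{kj}=\partial_j(y_i\cdot z_{kl})-\partial_l(y_i\cdot z_{kj}).\tag{2.1}$$
The next lemma is a form of the Gauss equation.

**Lemma 1.** *If $u,g\in W^{2,\infty}$ and $u$ induces $g$, then $T[u,g]$ is totally symmetric almost everywhere.*

*Proof.* We have $u_i\cdot u_{kl}=\frac12(\partial_kg_{il}+\partial_lg_{ik}-\partial_ig_{kl})$. By (2.1),
$$u_{ij}\cdot u_{kl}-u_{il}\cdot u_{kj}=\tfrac12(\partial_{il}g_{kj}+\partial_{kj}g_{il}-\partial_{ij}g_{kl}-\partial_{kl}g_{ij}).$$
So $T[u,g]$ is invariant under $j\leftrightarrow l$. It is also invariant under $i\leftrightarrow j$ and $k\leftrightarrow l$, and these three transpositions generate $S_4$. ∎

Call $(u,g)$ a **Gauss pair** if $|\nabla^2u|\le1$, $|\nabla^2g|\le1$, and $T[u,g]$ is totally symmetric almost everywhere. This property is preserved by rotations, by adding an affine map to $u$, and by the rescaling $(u,g)\mapsto r^{-2}(u,g)(a+r\,\cdot)$. For a Gauss pair, the equality $T_{1122}=T_{1212}$ reads
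$$K[u]:=u_{11}\cdot u_{22}-|u_{12}|^2=\partial_{12}g_{12}-\tfrac12(\partial_{11}g_{22}+\partial_{22}g_{11})=:\kappa[g].\tag{2.2}$$

For a constant real 4-tensor $W$, write $W[w]=\sum W^{ijkl}w_{ij}\cdot w_{kl}$. We say that $W$ *represents* the quartic form $\sum W^{ijkl}\zeta_i\zeta_j\zeta_k\zeta_l$. We identify a quartic form $L$ with the totally symmetric tensor representing it.

**Lemma 2.** *Let $(u,g)$ be a Gauss pair, and suppose $|\nabla^2w|\le1$ and $|\nabla w-\nabla u|\le\delta$. Let $\psi$ be smooth and compactly supported. If $N$ represents the zero form, then*
$$\Big|\int\psi\,(N[w]-N[u])\Big|\le C|N|\,\delta\,\|\nabla\psi\|_{L^1}.\tag{2.3}$$
*If $W$ represents $L$, then*
$$\Big|\int\psi\,\langle L-W,T[w,g]\rangle\Big|\le C|L-W|\,\delta\,\|\nabla\psi\|_{L^1}.\tag{2.4}$$

*Proof.* Put $z=w-u$ and
$$D_{ijkl}=\int\psi\,(w_{ij}\cdot w_{kl}-u_{ij}\cdot u_{kl})=\int\psi\,(z_{ij}\cdot w_{kl}+z_{kl}\cdot u_{ij}).$$
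Applying (2.1) to both terms gives $|D_{ijkl}-D_{ilkj}|\le C\delta\|\nabla\psi\|_{L^1}$. Also, $D$ is symmetric in $i,j$ and in $k,l$. Hence $D$ is within $C\delta\|\nabla\psi\|_{L^1}$ of its total symmetrization, which is orthogonal to $N$. This proves (2.3).

For $N=L-W$ we have $\langle N,T[u,g]\rangle=0$, so $\langle N,T[w,g]\rangle=N[w]-N[u]$. This gives (2.4). ∎

## 3. Passing from one scale to the next

Fix a real radial function $\gamma\in C_c^\infty(B_1)$ with $\int\gamma^2=1$. Put $\phi=\gamma^2$ and $\phi_r=r^{-n}\phi(\cdot/r)$. Fix also a smooth radial probability density with compact support in the unit ball of $\mathbb R^{n-1}$. Let $\phi^\xi_r$ be the probability measure on the hyperplane $\xi^\perp$ obtained by rescaling this density to radius $r$.

For a quartic form $L$, define
$$P_L(w;a,r)=\int\phi_r(x-a)\,\langle L,T[w,g](x)\rangle\,dx.$$
This is linear in $L$. When $|\nabla^2w|\le1$ and $|\nabla^2g|\le1$, it satisfies
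$$|P_L(w;a,r)|\le C|L|.\tag{3.1}$$

Throughout this section, $(u,g)$ is a Gauss pair on $B(a,2r)$, and
$$0<\theta\le\tfrac1{100},\qquad\lambda=\theta^{-2}r^{-1}.$$
The map $w:B(a,2r)\to\ell^2$ is smooth and satisfies
$$|\nabla^2w|\le1,\qquad|\nabla w-\nabla u|\le2\theta^4r.\tag{3.2}$$

**Lemma 3 (transport).** *Suppose that $L\ge0$ on $\mathbb R^n$ and that $L(\xi)=0$, where $1\le|\xi|\le2$. Put $\bar w=\phi^\xi_{\theta r}*w$. There is a point $a'$ with $|a'-a|\le r$ and $\operatorname{dist}(\lambda\xi\cdot a',\mathbb Z)\le\frac1{16}$ such that*
$$P_L(w;a',\theta^3r)\ge P_L(\bar w;a,r)-C\theta.$$
*The constant $C$ depends only on $n$ and an upper bound for $|L|$.*

**Lemma 4 (gain).** *Suppose that*
$$L\ge0\quad\text{and}\quad\inf_{\zeta\in\mathbb R^n}\big(L(\zeta)+L(\zeta+e_1)\big)>0.\tag{3.3}$$
*Put $\bar w=\phi_{\theta r}*w$ and $I=\int\phi_r(x-a)\,e^{\mathrm i\lambda x_1}\kappa[g]\,dx$. There is a point $a'$ with $|a'-a|\le r$ such that*
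$$P_L(w;a',\theta^3r)\ge P_L(\bar w;a,r)+c|I|^2-C\theta.$$
*The constants $c,C>0$ depend only on $n$ and $L$.*

### A variance identity

In both proofs we rescale to $a=0$ and $r=1$, so that $\lambda=\theta^{-2}$. This leaves $|I|$ unchanged and adds a constant $\tau$ to the phase $\lambda\xi\cdot x$. Subtracting the same linear map from $u$ and $w$, we assume $\nabla w(0)=0$.

Let $\nu$ be the symmetric probability measure defining $\bar w=\nu*w$. For $|h|\le\theta$, put
$$z^h=w(\cdot+h)-\bar w,\qquad f^h=\gamma z^h.$$
On $B_1$ we have $|z^h|+|\nabla z^h|\le C\theta$ and $|\nabla^2z^h|\le2$. Therefore
$$\nabla^2f^h=\gamma\nabla^2z^h+O(\theta),\qquad|\nabla^2f^h|\le C.\tag{3.4}$$

Let $W$ be a 4-tensor, and let $\rho$ be a bounded function invariant under translations by $\operatorname{supp}\nu$. Translating $\phi$ shows that, for $h\in\operatorname{supp}\nu$,
$$\int\phi\rho\,W[w(\cdot+h)]=\int\phi\rho\,W[w]+O(\theta).$$
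Now average over $h$. The cross terms between $\bar w$ and $z^h$ vanish, because $\int z^h\,d\nu(h)=0$. Using (3.4), we obtain
$$\int\phi\rho\,W[w]=\int\phi\rho\,W[\bar w]+\iint\rho\,W[f^h]\,dx\,d\nu(h)+O(\theta).\tag{3.5}$$
The implied constant depends only on $n$, $|W|$ and $\sup|\rho|$.

### Proof of Lemma 3

Rotate so that $\xi=|\xi|e_n$. Since $L$ has a minimum equal to $0$ at $e_n$, it contains no monomial $\zeta_n^4$ or $\zeta_i\zeta_n^3$. Hence $L$ is represented by a tensor $W$ with $|W|\le C|L|$ and
$$W^{ijkl}=0\quad\text{unless } i<n\text{ and }k<n.\tag{3.6}$$

*Step 1: positivity on hyperplanes.* We claim that, for smooth compactly supported $f$ and every $x_n$,
$$\int_{\mathbb R^{n-1}}W[f](x',x_n)\,dx'\ge0.\tag{3.7}$$
It suffices to treat scalar $f$. Write
$$L(\zeta',t)=A_0(\zeta')+A_1(\zeta')t+A_2(\zeta')t^2.$$
Since $L\ge0$, we have $A_0,A_2\ge0$ and $A_1^2\le4A_0A_2$.

Let $F$ be the unitary Fourier transform of $f$ in $x'$, and put $G=-\mathrm i\partial_nF$. For $i,j<n$, the transform of $f_{ij}$ is $-\zeta_i\zeta_jF$ and that of $f_{in}$ is $-\zeta_iG$. By (3.6) and Plancherel's theorem, the integral in (3.7) equals
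$$\int\big(A_0|F|^2+A_1\operatorname{Re}(F\bar G)+A_2|G|^2\big)\,d\zeta'\ge0.$$

*Step 2: a weight on thin slabs.* Fix a smooth 1-periodic function $\rho_0\ge0$ with mean $1$, supported in $[-\frac1{16},\frac1{16}]+\mathbb Z$. Put
$$\rho(x)=\rho_0(\lambda\xi\cdot x+\tau),\qquad\psi=\phi\rho.$$
Then $\rho-1=\partial_nR$ for a function $R(x_n)$ with $|R|\le C\theta^2$. Moreover,
$$\int\psi=1+O(\theta^2),\qquad\|\nabla\psi\|_{L^1}\le C\theta^{-2},\qquad\|\psi*\phi_{\theta^3}-\psi\|_{L^1}\le C\theta.$$
By the last estimate, (2.4) and (3.2),
$$\int\psi(x)P_L(w;x,\theta^3)\,dx=\int\psi\,\langle W,T[w,g]\rangle+O(\theta).\tag{3.8}$$
Write $\langle W,T[w,g]\rangle=W[w]+\Lambda$. By (3.6), $\Lambda$ is a linear combination of terms $\partial_i\partial_jg_{kl}$ with $i<n$.

*Step 3: the metric term.* Let $q=\partial_jg_{kl}$ and $i<n$. Two integrations by parts give
$$\int\phi(\rho-1)\,\partial_iq=\int R\,(\partial_i\phi\,\partial_nq-\partial_n\phi\,\partial_iq)=O(\theta^2).$$
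Thus $\int\psi\Lambda=\int\phi\Lambda+O(\theta^2)$.

*Step 4: the quadratic term.* The weight $\rho$ is nonnegative and depends only on $x_n$. So (3.5) and (3.7) give
$$\int\psi\,W[w]\ge\int\psi\,W[\bar w]-C\theta.$$
For $i<n$ we have $|\partial_n\bar w_{ij}|\le C/\theta$, since the derivative $\partial_i$ can be put on $\nu$. By (3.6), $|\partial_nW[\bar w]|\le C/\theta$. Therefore
$$\int\phi(\rho-1)W[\bar w]=-\int R\,\partial_n(\phi W[\bar w])=O(\theta).$$

*Conclusion.* By Steps 3 and 4, the right side of (3.8) is at least $\int\phi\langle W,T[\bar w,g]\rangle-C\theta$. Since $|\nabla\bar w-\nabla u|\le2\theta$, another application of (2.4) yields
$$\int\psi(x)P_L(w;x,\theta^3)\,dx\ge P_L(\bar w;0,1)-C\theta.$$
Choose $a'$ to maximize $P_L(w;\cdot,\theta^3)$ on $\operatorname{supp}\psi$. The lemma follows from $\psi\ge0$, $\int\psi=1+O(\theta^2)$ and (3.1). ∎

### Proof of Lemma 4

For smooth compactly supported $f$, put
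$$\mathcal E(f)=\int L[f]\,dx=\int L(\zeta)|\hat f(\zeta)|^2\,d\zeta\ge0.$$
We have $\|\phi*\phi_{\theta^3}-\phi\|_{L^1}\le C\theta^3$. So (3.5), with $W=L$ and $\rho=1$, gives
$$\int\phi(x)P_L(w;x,\theta^3)\,dx=P_L(\bar w;0,1)+\int\mathcal E(f^h)\,d\nu(h)+O(\theta).$$
It therefore suffices to prove that, for each $|h|\le\theta$ and $f=f^h$,
$$|I|\le C\mathcal E(f)^{1/2}+C\theta.\tag{3.9}$$

The tensor defining $K$ represents the zero form. By (2.2), and by (2.3) with $\psi=\phi e^{\mathrm i\lambda x_1}$,
$$I=\int\phi\,e^{\mathrm i\lambda x_1}K[w]+O(\theta^2).$$
Replacing $w$ by $w(\cdot+h)$ multiplies this integral by $e^{-\mathrm i\lambda h_1}$, up to an error $O(\theta)$.

Put $Y=\gamma\nabla^2\bar w$, so that $|Y|\le C$ and $|\nabla Y|\le C/\theta$. By (3.4),
$$\gamma\nabla^2w(\cdot+h)=Y+\nabla^2f+O(\theta).$$
Expanding the quadratic form $K$, we are left with three kinds of terms.

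*Terms quadratic in $Y$.* One integration by parts in $x_1$ bounds their integrals against $e^{\mathrm i\lambda x_1}$ by $C/(\lambda\theta)=C\theta$.

*Mixed terms.* By Plancherel's theorem, their contribution is at most
$$C\int|\hat Y(\zeta-\lambda e_1)|\,|\zeta|^2|\hat f(\zeta)|\,d\zeta.$$
Condition (3.3) implies $L(e_1)>0$. So there is $c_1>0$ such that $|\zeta|^4\le CL(\zeta)$ whenever $|\zeta-\lambda e_1|\le c_1\lambda$. That region contributes at most $C\mathcal E(f)^{1/2}$. Its complement contributes at most
$$C\lambda^{-1}\|\nabla Y\|_{L^2}\|\nabla^2f\|_{L^2}\le C\theta.$$

*The term $K[f]$.* We have $K[f]=\partial_{12}(f_1\cdot f_2)-\frac12\partial_{11}|f_2|^2-\frac12\partial_{22}|f_1|^2$. Hence
$$\Big|\int e^{\mathrm i\lambda x_1}K[f]\Big|=\frac{\lambda^2}2\Big|\int e^{\mathrm i\lambda x_1}|f_2|^2\Big|\le\frac{\lambda^2}2\int\zeta_2^2\,|\hat f(\zeta)|\,|\hat f(\zeta+\lambda e_1)|\,d\zeta.$$
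By (3.3) and homogeneity, $\lambda^2\le C\big(L(\zeta)^{1/2}+L(\zeta+\lambda e_1)^{1/2}\big)$. The shift by $\lambda e_1$ does not change $\zeta_2$. So the Cauchy–Schwarz inequality bounds the last expression by
$$C\|f_{22}\|_{L^2}\,\mathcal E(f)^{1/2}\le C\mathcal E(f)^{1/2}.$$

This proves (3.9). ∎

## 4. Two algebraic relations

Let $L$ satisfy (3.3). A **relation** for $L$ is a finite list of triples $(c_q,\xi_q,L_q)$ with these properties:

1. $|c_q|\le1$ and $1\le|\xi_q|\le2$.
2. $L_q$ is a nonnegative quartic form with $L_q(\xi_q)=0$.
3. $e_1\otimes e_1+\sum_qc_q\,\xi_q\otimes\xi_q=0$, and all partial sums have norm at most $10$.

Its **cost** is $\sum_q|L_q-L|$.

**Lemma 5.** *(a) On $\mathbb R^2$, the form $L=\zeta_1^4$ satisfies (3.3). For every integer $N\ge1$ it has a relation of length $3N$ and cost at most $CN^{-1/2}$.*

*(b) On $\mathbb R^4$, the Choi–Lam form [CL]*
$$L=\zeta_1^4+\zeta_2^2\zeta_3^2+\zeta_3^2\zeta_4^2+\zeta_4^2\zeta_2^2-4\zeta_1\zeta_2\zeta_3\zeta_4$$
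*satisfies (3.3) and has a relation of length $7$ and cost $0$.*

*Proof.* (a) Condition (3.3) is clear. For $|\sigma|\le1$, the form
$$L^\sigma=\zeta_1^4-4\sigma^3\zeta_1\zeta_2^3+3\sigma^4\zeta_2^4=(\zeta_1-\sigma\zeta_2)^2\big((\zeta_1+\sigma\zeta_2)^2+2\sigma^2\zeta_2^2\big)$$
is nonnegative, vanishes at $(\sigma,1)$, and satisfies $|L^\sigma-L|\le C|\sigma|^3$. Also,
$$-\tfrac12(\sigma,1)^{\otimes2}-\tfrac12(-\sigma,1)^{\otimes2}+(0,1)^{\otimes2}=-\sigma^2\,e_1\otimes e_1.$$
Take $\sigma=N^{-1/2}$ and repeat these three terms $N$ times, with the forms $L^\sigma,L^{-\sigma},L^0$. The cost is at most $CN\sigma^3=CN^{-1/2}$.

(b) Let $t$ be the real cube root of $\zeta_2\zeta_3\zeta_4$. By the arithmetic–geometric mean inequality,
$$L\ge\zeta_1^4+3t^4-4\zeta_1t^3=(\zeta_1-t)^2\Big(\tfrac13(\zeta_1-t)^2+\tfrac23(\zeta_1+2t)^2\Big)\ge\tfrac13(\zeta_1-t)^4.$$
Since $t$ does not depend on $\zeta_1$, this gives (3.3).

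The form $L$ vanishes at $e_2,e_3,e_4$. It also vanishes at the four vectors $\xi=(1,\pm1,\pm1,\pm1)$ whose entries have product $1$. These four vectors are orthogonal and have length $2$. Hence
$$e_1\otimes e_1+\sum_{i=2}^4e_i\otimes e_i-\tfrac14\sum_\xi\xi\otimes\xi=0.$$
Take $L_q=L$ for all seven terms. ∎

## 5. Proof of Theorem B

It suffices to treat $n=2$ and $n=4$. In higher dimensions, take $v$ independent of the extra variables and restrict any inducing map to the coordinate subspace.

Let $L$ be the form from Lemma 5, and write $\alpha=1/(2+2\beta)$. Thus $\beta>2$ if $n=2$, and $\beta=0$ if $n=4$.

### 5.1. The function $v$

Divide the positive integers into consecutive blocks, numbered $m=1,2,\dots$.

- The first index $p$ of each block is a **gain index**. For it, put $(c_p,\xi_p,L_p)=(1,e_1,L)$.
- The remaining indices are **transport indices**. Their triples $(c_p,\xi_p,L_p)$ run through a relation from Lemma 5. When $n=2$, block $m$ uses $N=\lceil m^\beta\rceil$.

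Let $m(p)$ be the number of the block containing $p$, and let $p^*$ be the gain index of that block. Then
$$p\le Cm(p)^{1+\beta},\qquad\sum_p|L_p-L|<\infty.\tag{5.1}$$
For $n=2$, the second statement holds because $\sum_m m^{-\beta/2}<\infty$.

Set $r_1=\lambda_0=1$ and
$$\varepsilon_m=\big(m\log(m+2)\big)^{-1/2},\qquad\theta_p=(p+9)^{-2},\qquad r_{p+1}=\theta_p^3r_p,\qquad\lambda_p=\theta_p^{-2}r_p^{-1}.$$
These parameters satisfy
$$\sum_m\varepsilon_m^2=\infty,\qquad\sum_p\theta_p<\infty,\qquad\lambda_{p-1}\le r_p^{-1}=\theta_p^2\lambda_p,\qquad\log\lambda_p\le Cp\log(p+2).\tag{5.2}$$

Fix smooth 1-periodic functions $\chi$ and $\eta$ such that:

- $0\le\chi\le1$, $\chi=1$ on $[-\frac18,\frac18]$, and $\chi=0$ outside $[-\frac14,\frac14]+\mathbb Z$;
- $\eta''=1$ on $[-\frac14,\frac14]$.

Let $X_p(x)$ be the product of $\chi(\lambda_q\xi_q\cdot x)$ over all transport indices $q<p$. Define $v=\sum_pv_p$, where
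$$v_p(x)=\varepsilon_{m(p)}\lambda_p^{-2}X_p(x)\cos(\lambda_{p^*}x_1)\cdot\begin{cases}-1,&p\text{ a gain index},\\ c_p\,\eta(\lambda_p\xi_p\cdot x),&p\text{ a transport index}.\end{cases}$$

### 5.2. Regularity

The factors of $X_p$ are bounded by $1$. So for $0\le j\le3$ we have $|\nabla^jX_p|\le C\lambda_{p-1}^j$, and therefore
$$|\nabla^jv_p|\le C\varepsilon_{m(p)}\lambda_p^{j-2}.\tag{5.3}$$
Separating the term in which both derivatives fall on the fastest factor gives
$$\nabla^2v_p=X_pt_pZ_p+O(\varepsilon_{m(p)}\theta_p^2),\qquad Z_p=\varepsilon_{m(p)}\cos(\lambda_{p^*}x_1)\,c_p\,\xi_p\otimes\xi_p.$$
Here $t_p=1$ for a gain index, and $t_p=\eta''(\lambda_p\xi_p\cdot x)$ for a transport index.

Fix $x$. By property 3 of a relation, the $Z_q$ sum to zero over each block, and
$$\Big|\sum_{q=p}^{p'}Z_q\Big|\le C\varepsilon_{m(p)}\qquad\text{for all }p'\ge p.$$
The sequence $X_q(x)\in[0,1]$ is nonincreasing. Summation by parts therefore gives the same bound for $\sum_{q=p}^{p'}X_qZ_q$.

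If $t_q(x)\ne1$, then $X_{q'}(x)=0$ for all $q'>q$. So $X_q(x)(t_q(x)-1)$ is nonzero for at most one $q$. We conclude that
$$\Big\|\sum_{q=p}^{p'}\nabla^2v_q\Big\|_{L^\infty}\le C\varepsilon_{m(p)}.\tag{5.4}$$
By (5.3) and (5.4), the series for $v$ converges in $C^2$.

Let $0<d=|x-y|\le\frac12$. Choose $p$ with $\lambda_{p-1}\le d^{-1/2}<\lambda_p$. Using (5.3) for the terms $q<p$ and (5.4) for the rest, we get
$$|\nabla^2v(x)-\nabla^2v(y)|\le Cd^{1/2}+C\varepsilon_{m(p)}.$$
By (5.1) and (5.2),
$$\log\tfrac1d\le2\log\lambda_p\le C\varepsilon_{m(p)}^{-2(1+\beta)}.$$
Thus $\varepsilon_{m(p)}\le C(\log\frac1d)^{-\alpha}$, which proves the stated modulus of continuity.

### 5.3. Oscillation of the curvature

Let $g=g_0+s\,v\,dx_2^2$, so that $\kappa[g]=\kappa[g_0]-\frac s2\partial_{11}v$. We work in a fixed ball on whose closure $g_0$ is smooth. Constants may now depend on $g_0$ and $s$.

Suppose that $p$ is a gain index and that $X_p=1$ on $B(a,r_p)$. We claim that
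$$\int\phi_{r_p}(x-a)\,e^{\mathrm i\lambda_px_1}\kappa[g]\,dx=-\tfrac s4\,\varepsilon_{m(p)}+O(\theta_p^2).\tag{5.5}$$
There are three contributions.

- The function $\kappa[g_0]-\frac s2\sum_{q<p}\partial_{11}v_q$ is $O(1)$ by (5.4). Its gradient is $O(r_p^{-1})$ by (5.2) and (5.3). Integration by parts bounds its contribution by $C/(\lambda_pr_p)=C\theta_p^2$.
- We have $\sum_{q>p}|\nabla v_q|\le C/\lambda_{p+1}$. Moving one derivative onto the test function bounds the contribution of these terms by $C\lambda_p/\lambda_{p+1}\le C\theta_p^2$.
- On $B(a,r_p)$ we have $\partial_{11}v_p=\varepsilon_{m(p)}\cos(\lambda_px_1)$. Also, $\int\phi_{r_p}(x-a)e^{\mathrm i\lambda_px_1}\cos(\lambda_px_1)\,dx=\frac12+O(\theta_p^2)$.

This proves (5.5).

### 5.4. Nonexistence

Suppose that a $C^{1,1}$ map $u$ induces $g$ near $0$. Choose $p_0$ so large that $u$ is defined and has Lipschitz gradient near the closure of $B(0,4r_{p_0})$. Replace $(u,g)$ by $(u/A,g/A^2)$ for a large constant $A$; this only rescales $g_0$ and $s$. By Lemma 1, $(u,g)$ is then a Gauss pair on that ball.

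Fix any $p_1>p_0$. All constants below are independent of $p_1$. Define maps by backward induction:
$$w^{(p_1)}=\phi_{\theta_{p_1}r_{p_1}}*u,\qquad w^{(p)}=\nu_p*w^{(p+1)}\quad(p_0\le p<p_1).$$
Here $\nu_p=\phi_{\theta_pr_p}$ for a gain index, and $\nu_p=\phi^{\xi_p}_{\theta_pr_p}$ for a transport index.

Each $w^{(p)}$ is smooth on $B(0,3r_{p_0})$. It is an average of translates of $u$ by vectors of length at most $\sum_{q\ge p}\theta_qr_q\le2\theta_pr_p$. Hence
$$|\nabla^2w^{(p)}|\le1,\qquad|\nabla w^{(p+1)}-\nabla u|\le2\theta_{p+1}r_{p+1}\le2\theta_p^4r_p.$$
So $w^{(p+1)}$ satisfies (3.2) with $r=r_p$ and $\theta=\theta_p$.

We now choose centres $a_p$ by forward induction, so that the balls $B(a_p,2r_p)$ are nested and
$$X_p=1\quad\text{on }B(a_p,2r_p).\tag{5.6}$$
Put $\Pi_p=P_L(w^{(p)};a_p,r_p)$.

Start with $a_{p_0}=0$. Then (5.6) holds, because $|\lambda_q\xi_q\cdot x|\le4\theta_q\le\frac18$ for $q<p_0$ and $|x|\le2r_{p_0}$.

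*If $p$ is a gain index,* take $a_{p+1}$ from Lemma 4. By (5.5),
$$\Pi_{p+1}\ge\Pi_p+c\,s^2\varepsilon_{m(p)}^2-C\theta_p.$$

*If $p$ is a transport index,* take $a_{p+1}$ from Lemma 3, applied to $L_p$ and $\xi_p$. The norms $|L_p|$ are bounded. By (3.1),
$$\Pi_{p+1}\ge\Pi_p-C\theta_p-C|L_p-L|.$$

In both cases $|a_{p+1}-a_p|\le r_p$, so the balls are nested. At a gain index, $X_{p+1}=X_p$. At a transport index, the phase $\lambda_p\xi_p\cdot x$ stays within $\frac1{16}+4\theta_p\le\frac18$ of an integer on the new ball. So (5.6) persists.

Adding these inequalities, we obtain
$$c\,s^2\sum_{\substack{p_0\le p<p_1\\ p\text{ gain}}}\varepsilon_{m(p)}^2\le\Pi_{p_1}-\Pi_{p_0}+C\sum_p\big(\theta_p+|L_p-L|\big).$$
By (3.1), (5.1) and (5.2), the right side is bounded independently of $p_1$. The left side tends to infinity as $p_1\to\infty$. This contradiction proves Theorem B. ∎

## 6. Proof of Theorem A

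The $C^2$ metrics on $M$ form an open subset of a Banach space, hence a Baire space. Choose countably many coordinate balls $B$, each relatively compact in its chart, so that every nonempty open set contains one of them. For $A\in\mathbb N$, let $\mathcal F(B,A)$ be the set of metrics induced on $B$ by a map $u:B\to\ell^2$ with $\operatorname{Lip}(\nabla u)\le A$. It suffices to show that each $\mathcal F(B,A)$ is closed and has empty interior.

*Closedness.* Suppose $g^{(k)}\to g$, with $g^{(k)}\in\mathcal F(B,A)$. Choose inducing maps $u^{(k)}$ that vanish at the centre of $B$. These maps and their gradients are uniformly bounded and uniformly Lipschitz.

Fix a countable dense set $D\subset B$. List the vectors $u^{(k)}(x)$ and $\partial_iu^{(k)}(x)$, for $x\in D$, in an order independent of $k$. Their closed span contains the image of $u^{(k)}$. By Gram–Schmidt, we may compose $u^{(k)}$ with a linear isometry of this span into $\ell^2$ so that the $j$-th vector of the list lies in $\mathbb R^j\subset\ell^2$.

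Along a diagonal subsequence, all these vectors converge. The Lipschitz bounds then give uniform convergence of $u^{(k)}$ and $\nabla u^{(k)}$. The limit shows that $g\in\mathcal F(B,A)$.

*Empty interior.* Every nonempty open set of metrics contains a smooth metric $g_0$. Centre the coordinates at the centre of $B$, and choose $\psi\in C_c^\infty(B)$ equal to $1$ near $0$. For small $s\ne0$, the open set also contains $g_0+s\,\psi v\,dx_2^2$. By Theorem B, this metric is not in $\mathcal F(B,A)$. ∎

**Remark.** The complement of $\mathcal F(B,A)$ is open and dense, so the smooth metrics in it are dense too. Thus, even among smooth metrics that are $C^2$-close to a given one, there is no uniform $C^2$ bound for isometric immersions, whatever the codimension.

## 7. Proof of Theorem C

The notation in this section is independent of Sections 3–6. We work on $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, and $\|\cdot\|_m$ denotes the $C^m$ norm.

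### 7.1. The free map and the smoothing operators

Fix $t>0$, and let $\Psi$ be a positive multiple of the truncated heat kernel map
$$x\mapsto\big(e^{-t|k|^2/2}\cos k\cdot x,\ e^{-t|k|^2/2}\sin k\cdot x\big)_{k\in\mathbb Z^d,\ 0<|k|\le2}.$$
This map is *free*: its first and second partial derivatives are linearly independent at each point. Indeed, a linear relation among them gives a real linear form $\ell$ and a real quadratic form $Q$ with $\mathrm i\ell(k)-Q(k)=0$ for all these $k$. Taking $k=e_a$ and $k=e_a+e_b$ shows that $\ell=Q=0$.

Choose $\delta_0>0$ so that every map $U$ with $\|U-\Psi\|_2\le2\delta_0$ is free. Let $P$ be the matrix with rows $\partial_aU$ and $\partial_{ab}U$ for $a\le b$. As in [WZ], the right inverse $P^T(PP^T)^{-1}$ gives, for each symmetric 2-tensor $f$, a solution $z=E(U)f$ of
$$\partial_aU\cdot z=0,\qquad\partial_{ab}U\cdot z=-\tfrac12f_{ab}.$$
Write $(dy\odot dz)_{ab}=\frac12(\partial_ay\cdot\partial_bz+\partial_by\cdot\partial_az)$. Then
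$$2\,dU\odot d\big(E(U)f\big)=f.\tag{7.1}$$
The matrix $E(U)(x)$ is a smooth function of $(\nabla U(x),\nabla^2U(x))$. This function and each of its derivatives are bounded in the range $\|U-\Psi\|_2\le\delta_0$.

For $j\ge0$, let $S_j$ be the Fourier multiplier $\mu(2^{-j}k)$. Here $\mu$ is smooth, real and even, equals $1$ for $|k|\le1$, and vanishes for $|k|\ge2$. Put $S_{-1}=0$ and $\Delta_j=S_j-S_{j-1}$. We use the standard estimates
$$\begin{aligned}\|S_jf\|_m&\le C2^{(m-l)j}\|f\|_l&&(m\ge l),\\ \|f-S_jf\|_m&\le C2^{(m-l)j}\|f\|_l&&(m\le l),\\ \|\Delta_jf\|_m&\le C2^{(m-l)j}\|f\|_l&&(\text{all }m,l).\end{aligned}\tag{7.2}$$

### 7.2. A perturbation theorem

**Proposition 6.** *There is $\epsilon>0$, depending on $\Psi$, with the following property. If $h$ is a $C^2$ symmetric 2-tensor on $\mathbb T^d$ and $\sum_{j\ge0}\|h-S_{j-1}h\|_2^2\le\epsilon^2$, then $d\Psi\cdot d\Psi+h$ is induced by a $C^2$ map with the same target as $\Psi$.*

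*Proof.* Put
$$b_j=\sum_{i\ge0}2^{-|i-j|/4}\|h-S_{i-1}h\|_2,\qquad B_p=\Big(\sum_{j\ge p}b_j^2\Big)^{1/2}.$$
Then $B_0\le C\epsilon$ and $b_i\le2^{|i-j|/4}b_j$. For $j\ge1$ we have $\Delta_jh=\Delta_j(h-S_{j-2}h)$. Hence, for all $j\ge0$,
$$\|h-S_{j-1}h\|_2\le b_j,\qquad\|\Delta_jh\|_m\le C2^{(m-2)j}b_j\quad(m\le4).\tag{7.3}$$

*The iteration.* Starting from $y_0=0$ and $F_{-1}=R_{-1}=0$, define
$$\begin{gathered}F_j=S_j\Big(h-\sum_{i<j}R_i\Big),\qquad f_j=F_j-F_{j-1},\\ E_j=E(\Psi+S_jy_j),\qquad z_j=E_jf_j,\qquad y_{j+1}=y_j+z_j,\\ R_j=2\,d(y_j-S_jy_j)\odot dz_j+dz_j\odot dz_j.\end{gathered}$$
By (7.1) and induction, $\Psi+y_{j+1}$ induces
$$d\Psi\cdot d\Psi+F_j+\sum_{i\le j}R_i.\tag{7.4}$$

We will choose $A\ge1$, and then $\epsilon$ so small that $A^2B_0\le1$. Constants $C$ below are independent of $A$, $\epsilon$ and $j$. The inductive hypothesis at stage $j$ is
$$\|z_i\|_m\le A2^{(m-2)i}b_i\quad(i<j,\ m\le4),\qquad\|S_iy_i\|_2\le\delta_0\quad(i\le j).\tag{7.5}$$
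It holds for $j=0$. Assume it for $j$.

*Step 1: the size of $z_j$.* Summing (7.5) gives
$$\|y_i\|_m\le CA2^{(m-2)i}b_i\qquad(i\le j,\ m=3,4).\tag{7.6}$$
By (7.2), the same bound holds for $\|y_i-S_iy_i\|_m$ when $m\le4$, and for $\|S_iy_i\|_m$ when $3\le m\le6$. The chain rule and $Ab_i\le1$ then give
$$\|E_i\|_0\le C,\qquad\|\nabla^mE_i\|_0\le C2^{mi}(2^{-i}+Ab_i)\qquad(i\le j,\ 1\le m\le4).\tag{7.7}$$
The product rule gives
$$\|R_i\|_m\le CA^22^{(m-2)i}b_i^2\qquad(i<j,\ m\le3).\tag{7.8}$$

Now
$$f_i-\Delta_ih=-\Delta_i\sum_{l<i-1}R_l-S_iR_{i-1}.$$
By (7.8), the sum has $C^3$ norm at most $CA^22^ib_i^2$. So (7.2) and (7.8) yield
$$\|f_i-\Delta_ih\|_m\le CA^22^{(m-2)i}b_i^2\qquad(i\le j,\ m\le4).\tag{7.9}$$
Since $A^2b_i\le1$, estimates (7.3), (7.7) and (7.9) give
$$\|f_i\|_m+\|z_i\|_m\le C_*2^{(m-2)i}b_i\qquad(i\le j,\ m\le4),\tag{7.10}$$
with $C_*$ independent of $A$. Fix $A=\max(1,C_*)$. This proves the first part of (7.5) at stage $j+1$.

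*Step 2: summation in $C^2$.* The sequence $b_i$ need not be summable, so we use cancellation. Put $H_i=\nabla^2(h-S_{i-1}h)$, so that $\|H_i\|_0\le b_i$. By (7.7), (7.9) and (7.10), for $i\le j$,
$$\nabla^2z_i=E_i(H_i-H_{i+1})+O(2^{-i}b_i+A^2b_i^2).$$
For $i<j$, estimates (7.2), (7.5) and (7.6) give
$$\|E_{i+1}-E_i\|_0\le C\|S_{i+1}z_i+\Delta_{i+1}y_i\|_2\le CAb_i.$$
Summation by parts gives
$$\sum_{i=p}^jE_i(H_i-H_{i+1})=E_pH_p-E_jH_{j+1}+\sum_{i=p}^{j-1}(E_{i+1}-E_i)H_{i+1}.$$
Together with $\|z_i\|_1\le C2^{-i}b_i$, these estimates show that
$$\Big\|\sum_{i=p}^jz_i\Big\|_2\le C(B_p+A^2B_p^2)\le CB_p.\tag{7.11}$$
In particular, $\|S_{j+1}y_{j+1}\|_2\le CB_0\le\delta_0$ if $\epsilon$ is small. This closes the induction.

*The limit.* Since $B_p\to0$, (7.11) shows that $y_j$ converges in $C^2$ to a map $y$. By (7.8), $\sum R_i$ converges uniformly, so $F_j\to h-\sum R_i$ uniformly. By (7.4), $\Psi+y$ induces $d\Psi\cdot d\Psi+h$. ∎

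### 7.3. Completion of the proof

Embed $M$ smoothly in $\mathbb T^d$, with $d=2n+1$. Pull $g$ back by a tubular neighbourhood projection and multiply by a cutoff. This gives a $C^2$ symmetric tensor $G$ on $\mathbb T^d$ whose restriction to $TM$ is $g$.

The function
$$\omega_G(r)=\sup_{|y|\le r}\|G(\cdot+y)-G\|_2$$
is nondecreasing and subadditive, and the hypothesis on $g$ gives $\int_0^1\omega_G(r)^2\,dr/r<\infty$. The operator $S_j$ is convolution with a Schwartz function of integral $1$, rescaled to size $2^{-j}$. So $\|G-S_jG\|_2\le C\omega_G(2^{-j})$, and
$$\sum_{j\ge0}\|G-S_{j-1}G\|_2^2<\infty.$$

Choose the multiple in the definition of $\Psi$ so small that $g-(d\Psi\cdot d\Psi)|_{TM}$ is positive definite. Put $h=G-S_NG$. The smoothing operators commute, so
$$\|h-S_{j-1}h\|_2\le C\min\big(\|G-S_{j-1}G\|_2,\ \|G-S_NG\|_2\big).$$
By dominated convergence, Proposition 6 applies to $h$ when $N$ is large. Let $u'$ be the resulting $C^2$ map.

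For large $N$, the tensor $(S_NG-d\Psi\cdot d\Psi)|_{TM}$ is a smooth Riemannian metric on $M$. By Nash's theorem [N], it is induced by a smooth embedding $u''$ into a Euclidean space whose dimension depends only on $n$. Then $(u'|_M,u'')$ is a $C^2$ embedding, and it induces
$$\big(d\Psi\cdot d\Psi+h+S_NG-d\Psi\cdot d\Psi\big)\big|_{TM}=g.$$
This proves Theorem C. ∎
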